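\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\rr}{\mathbb R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cX}{\mathcal X}
\newcommand{\cH}{\mathcal H}
\newcommand{\fh}{\mathfrak h}
\newcommand{\ii}{\mathrm i}
\newcommand{\ee}{\mathrm e}
\newcommand{\G}{\mathrm G}
\newcommand{\sfs}{\mathsf s}
\newcommand{\coinf}{C_0^\infty}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\artanh}{artanh}

\begin{document}
\title{Renormalized entanglement entropy of Hadamard states}
\author{Claude}
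\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the ultraviolet divergence of the entanglement entropy of a Klein-Gordon field on a globally hyperbolic space-time is the same in all Hadamard states, quasi-free or not. In any bounded region, the difference of the von Neumann entropies of two such states, computed on finitely many field modes, has a finite limit which does not depend on the choice of modes. When the entropy is regularized by mutual information, its divergence depends only on the germ of the space-time along the entangling surface.

As an application, we express relative entropy as modular energy minus entropy difference. This gives the generalized second law and the quantum null energy condition on the de Sitter horizon, for all Hadamard states, in terms of von Neumann entropies.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Hadamard states and entropy}
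Semi-classical gravity uses two divergent quantities attached to a state of a quantum field. The first is the expected stress-energy tensor. Its divergence is the same in all Hadamard states, so that it can be renormalized, and this is a principal motive for constructing such states, as G\'erard and Wrochna do in \cite{GW}. The second is the entanglement entropy of a region \cite{BKLS}, which enters the generalized entropy ${\rm Area}/4G+S$ of a horizon.

It has long been assumed that the entropy behaves like the stress-energy tensor: its divergence should be independent of the state and determined by the geometry at the boundary of the region \cite{HLW,SU}. The original formulations of Casini's form of the Bekenstein bound \cite{Ca}, of Wall's proof of the generalized second law \cite{Wa} and of the quantum null energy condition \cite{BFKLW} rest on assumptions of this kind. State independence is not a formal matter. Marolf and Wall \cite{MW} found interacting theories where it fails, and gave an argument with Feynman diagrams that it should hold for regular states of free fields. Nor does it follow from the local quasi-equivalence of states \cite{Ve}, since entropy differences between normal states can be infinite (Remark \ref{rem:normal}).

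We prove both expectations for the Klein-Gordon field, on all globally hyperbolic space-times and for all Hadamard states.

\subsection{Results}
Let $B$ be a relatively compact open subset of a Cauchy surface. A finite dimensional symplectic space $V$ of Cauchy data supported in $B$ describes finitely many oscillators, on which a state $\omega$ has an ordinary von Neumann entropy $S_V(\omega)$.
\begin{enumerate}
\item \emph{State independence} (Theorem \ref{thm:main}). For any two Hadamard states, $S_V(\omega_1)-S_V(\omega_2)$ is bounded uniformly in $V$. The limit
\[
\Delta S_B(\omega_1,\omega_2)=\lim_{n\to\infty}\bigl(S_{V_n}(\omega_1)-S_{V_n}(\omega_2)\bigr)
\]
exists, and is the same, for all sequences $V_n$ which exhaust the data in $B$. The states need not be pure or quasi-free, and $\partial B$ is arbitrary.

\item \emph{Locality} (Theorem \ref{thm:local}). The mutual information $I_\epsilon$ between the two sides of a corridor of width $2\epsilon$ around $\partial B$ is finite. If two space-times agree near $\partial B$, the difference of their functions $I_\epsilon$ converges as $\epsilon\to0$, whatever the states and whatever the geometry elsewhere. A renormalized entropy is therefore obtained by subtracting a counterterm which depends only on the germ of the space-time along $\partial B$. For pure states on a compact Cauchy surface and smooth $\partial B$, the regulators in (1) and (2) give the same entropy differences.

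\item \emph{Entropy and energy} (Theorems \ref{thm:casini} and \ref{thm:dS}). Let $\omega_0$ be a quasi-free Hadamard state. If its smooth coherent excitations have finite relative entropy in $B$, then so do all Hadamard states, and the relative entropy is the modular energy minus $\Delta S_B(\omega,\omega_0)$. For every cut of the de Sitter horizon the modular energy is the usual integral of $T_{vv}$. The generalized second law follows, to first order in $G$, and so does the quantum null energy condition, using Faulkner's convexity theorem \cite{Fa}.
\end{enumerate}
We do not expand the counterterm in powers of $\epsilon$. We also do not treat regulators which modify the dynamics, such as brick walls.

\subsection{Methods}
The only microlocal input is the fact, taken from \cite{JS,GW}, that Hadamard covariances are pseudo-differential on a Cauchy surface. There are then two difficulties.

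The first is that the entropy of an oscillator is an unbounded function of its covariance, and that arbitrarily mixed oscillators are present near $\partial B$. We split off the unbounded part as a ratio of two determinants. One of them involves only the symplectic form and cancels between the two states. What remains obeys a bound independent of the number of modes.

The second is that the Hadamard condition concerns only the two-point function, which does not determine the entropy. We show that between any two nested regions there is a subsystem on which the associated quasi-free state has finite entropy. This controls the departure from Gaussianity. It also lets us cut out a neighborhood of $\partial B$ and transplant it into another space-time.

The closest earlier work is the following.
\begin{enumerate}
\item[(i)] Kudler-Flam, Leutheusser, Rahman, Satishchandran and Speranza \cite{KLRSS} define entropy differences in general field theories through crossed products, and deduce the Bekenstein bound and the quantum null energy condition. See \cite{FS} for the second law. Their definition takes as input a one-sided modular Hamiltonian, which is ambiguous by a boundary term, and states of finite relative entropy. Here the entropies are those of density matrices of the field itself, no such choice is made, and finiteness is proved.
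\item[(ii)] Truncation to finitely many modes is used in \cite{So,BS,AHM}, and the mutual information regulator in \cite{CHMY}. The measure of non-Gaussianity that we use is that of \cite{GPB}.
\item[(iii)] Intermediate type I factors go back to \cite{DL}. Longo and Xu \cite{LX1,LX2} proved finiteness of mutual information and of the entropy of such factors for chiral free fields. Bounds on related entanglement measures in curved space-time are in \cite{HS}.
\item[(iv)] Relative entropies of coherent states are computed in \cite{CLR}, and on horizons in \cite{HI,DFG}. Recent results for other classes of states include \cite{FrS,Pi}.
\end{enumerate}

\subsection{Plan of the paper}
Section \ref{sec:bos} deals with abstract bosonic systems, and Section \ref{sec:had} collects what we need about Hadamard states. The three results above are proved in Sections \ref{sec:diff}, \ref{sec:loc} and \ref{sec:en}. Two auxiliary proofs are deferred to Appendix \ref{app}.

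\section{Entropy of bosonic states}\label{sec:bos}

\subsection{Notation}
Let $\cH$ be a separable real Hilbert space with a bounded antisymmetric form $\sigma$. A subspace $Y$ is \emph{symplectic} if $\sigma$ is non-degenerate on it. We write $Y^\sigma$ for its $\sigma$-orthogonal and $\cF(Y)$ for the set of its finite dimensional symplectic subspaces. Between symplectic subspaces, $\oplus$ denotes a $\sigma$-orthogonal sum. If $Y$ is symplectic, each of its finite dimensional subspaces lies in an element of $\cF(Y)$.

The orthogonal projection onto $\overline Y$ is denoted by $\pi_Y$. Operators are extended to the complexification of $\cH$, and forms are extended sesquilinearly.

A sequence of subspaces $Y_n\subset\overline Y$ \emph{exhausts} $Y$ if $\dist(f,Y_n)\to0$ for all $f\in Y$. Then $\pi_{Y_n}\to\pi_Y$ strongly. If moreover $Y_n\in\cF(\overline Y)$, we call the sequence a \emph{cutoff} of $Y$.

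We denote by $\cJ$ the ideal of compact operators whose singular values $\mu_l$ decrease faster than any power of $l$. We write $b\approx b'$ if $b-b'\in\cJ$, and use the same notation for bounded forms.

The Weyl operators $W(f)=\ee^{\ii\phi(f)}$ satisfy $W(f)W(h)=\ee^{-\ii\sigma(f,h)/2}W(f+h)$. A state $\omega$ has \emph{finite second moments} if it is regular and its GNS vector $\Omega$ is in the domain of all the $\phi(f)$. Its mean $m$ and covariance $\eta$ are then defined by
\[
m(f)=\omega(\phi(f)),\qquad \omega(\phi(f)\phi(h))=m(f)m(h)+\eta(f,h)+\tfrac\ii2\sigma(f,h).
\]
We denote by $\omega^\G$ the quasi-free state with the same moments, $\omega^\G(W(f))=\ee^{\ii m(f)-\eta(f,f)/2}$.

We call $\omega$ \emph{admissible} if in addition $m$ is bounded and $\eta$ is equivalent to the scalar product of $\cH$. In this section all states are admissible. Taking $\eta$ as scalar product, we define an operator $a$ by
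\begin{equation}\label{eq:a}
\eta(f,ah)=\tfrac\ii2\sigma(f,h).
\end{equation}
It is selfadjoint, $\ii a$ is real, and $\|a\|\le1$ by positivity of the state. We set $a_Y=\pi_Ya\pi_Y$.

\subsection{Finitely many modes}
For $V\in\cF(\cH)$, the restriction of $\omega$ to the Weyl algebra of $V$ is given by a density matrix $\rho_V$ in the Schr\"odinger representation. We set $S_V(\omega)=-\Tr\rho_V\log\rho_V$.

If $\pm x_l$, with $0<x_l\le1$, are the eigenvalues of $a_V$ on $V$, then \cite{HSH}
\begin{equation}\label{eq:gauss}
S_V(\omega^\G)=\sum_l\sfs\Bigl(\frac1{2x_l}\Bigr),\qquad \sfs(\nu)=(\nu+\tfrac12)\log(\nu+\tfrac12)-(\nu-\tfrac12)\log(\nu-\tfrac12).
\end{equation}
Expanding the logarithms gives
\begin{equation}\label{eq:series}
\sfs\Bigl(\frac1{2x}\Bigr)=-\log x+\sum_{k\ge1}\frac{1-x^{2k}}{2k(2k+1)},\qquad 0<x\le1.
\end{equation}
The logarithm of the density matrix $\rho_V^\G$ of $\omega^\G$ is quadratic in the fields on its support. This support contains that of $\rho_V$, because the pure modes of $\rho^\G_V$ have zero occupation number in $\rho_V$. Hence
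\[
D_V(\omega):=S_V(\omega^\G)-S_V(\omega)=S(\rho_V\|\rho_V^\G)
\]
is a relative entropy. In particular it is non-negative and increases with $V$.

For a subspace $Y$, and for $\sigma$-orthogonal symplectic subspaces $Y_1,Y_2$, we set
\[
D_Y(\omega)=\sup_{V\in\cF(Y)}D_V(\omega),\qquad
I_\omega(Y_1:Y_2)=\sup_{V_i\in\cF(Y_i)}\bigl(S_{V_1}+S_{V_2}-S_{V_1\oplus V_2}\bigr)(\omega).
\]
The last expression increases with $V_1,V_2$ and is at most $2S_{V_1}(\omega)$, see \cite{OP}. Its supremum is the \emph{mutual information}. For four mutually $\sigma$-orthogonal symplectic subspaces we have, in $[0,\infty]$,
\begin{multline}\label{eq:chain}
I(Z_1\oplus Y_1:Z_2\oplus Y_2)+I(Z_1:Y_1)+I(Z_2:Y_2)\\
=I(Z_1:Z_2)+I(Y_1:Y_2)+I(Z_1\oplus Z_2:Y_1\oplus Y_2).
\end{multline}
Indeed, in finite dimension both sides equal the sum of the four entropies minus the total entropy, and all six terms are monotone.

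\begin{lemma}\label{lem:approx}
\begin{enumerate}
\item If $(Y_n)$ exhausts $Y$ and $V\in\cF(\overline Y)$, there are, for large $n$, symplectic maps $\iota_n:V\to Y_n$ converging to the inclusion of $V$.
\item If symplectic maps $\iota_n:V\to\cH$ converge to the inclusion, then $\rho_{\iota_nV}\to\rho_V$ in trace norm, after identification by $\iota_n$, and $S_{\iota_nV}(\omega)\to S_V(\omega)$.
\item If $(Y_n)$ exhausts $Y$, then $D_{Y_n}(\omega)\to D_Y(\omega)$. Likewise $I_\omega(Y_1:Y_2)$ is the limit of its values along any cutoffs of $Y_1$ and $Y_2$.
\item If $Y$ has a cutoff with $S_{V_n}(\omega^\G)\le c$, then $D_Y(\omega)\le c$. If $Y$ is symplectic, then also $I_\omega(Y:Y')\le2c$ for all symplectic $Y'\subset Y^\sigma$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), approximate a symplectic basis of $V$ and apply the symplectic Gram-Schmidt procedure. For (2), the bound
\begin{equation}\label{eq:weyl}
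\|(W(f)-W(h))\Omega\|\le\|\phi(f-h)\Omega\|+\tfrac12|\sigma(f,h)|
\end{equation}
shows that the characteristic functions converge. The second moments are bounded. Density matrices of bounded oscillator energy form a compact set in trace norm, on which the entropy is continuous \cite{We}. This proves (2).

By (1) and (2) for a constant sequence, $D_Y=D_{\overline Y}$, so $D_{Y_n}\le D_Y$. They also give $\liminf D_{Y_n}\ge\lim D_{\iota_nV}=D_V$ for each $V\in\cF(Y)$. The same argument applies to $I_\omega$, and (4) follows from (3).
\end{proof}

\subsection{Comparison of two states}
Let $\omega_1,\omega_2$ be two states with $\eta_1\approx\eta_2$. We use $\eta_2$ as scalar product, define $a$ from $\eta_2$, and write $\eta_1(f,h)=\eta_2(f,(1+\tau)h)$. Thus $\tau\in\cJ$ and $1+\tau$ is positive and invertible. For any subspace $Y$ we set
\[
\tau_Y=\pi_Y\tau\pi_Y,\qquad b_Y=(1+\tau_Y)^{-1/2}a_Y(1+\tau_Y)^{-1/2}.
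\]
Positivity of $\omega_1$ gives $\pm a\le1+\tau$, so $\|b_Y\|\le1$. Define
\begin{equation}\label{eq:F}
F_Y=\frac12\log\det(1+\tau_Y)-\sum_{k\ge1}\frac{\Tr\bigl(b_Y^{2k}-a_Y^{2k}\bigr)}{4k(2k+1)}.
\end{equation}

\begin{proposition}\label{prop:F}
\begin{enumerate}
\item $F_V=S_V(\omega_1^\G)-S_V(\omega_2^\G)$ for $V\in\cF(\cH)$.
\item The series \eqref{eq:F} converges and $|F_Y|\le C\sum_l\mu_l(\tau)^{1/2}$, where $C$ depends only on $\|\tau\|$ and $\|(1+\tau)^{-1}\|$.
\item If $\pi_{Y_n}\to\pi_Y$ strongly, then $F_{Y_n}\to F_Y$.
\end{enumerate}
\end{proposition}
\begin{proof}
On $V$, the operator \eqref{eq:a} of $\omega_1$ is $(1+\tau_V)^{-1}a_V$, which is similar to $b_V$. We apply \eqref{eq:gauss} and \eqref{eq:series} to both states. The terms $-\log x$ contribute
\[
-\tfrac12\log|\det b_V|+\tfrac12\log|\det a_V|=\tfrac12\log\det(1+\tau_V),
\]
with determinants taken on $V$. The other terms give the series. This proves (1).

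Set $r_Y=(1+\tau_Y)^{-1/2}-1$. Then $b_Y-a_Y=r_Ya_Y(1+r_Y)+a_Yr_Y$, so that
\begin{equation}\label{eq:sv}
\mu_{2l-1}(b_Y-a_Y)\le C\mu_l(\tau).
\end{equation}
If $\pi_{Y_n}\to\pi_Y$ strongly, then $a_{Y_n}\to a_Y$ and $b_{Y_n}\to b_Y$ strongly, while $\tau_{Y_n}\to\tau_Y$ and $r_{Y_n}\to r_Y$ in trace norm. Hence $b_{Y_n}-a_{Y_n}$ converges in trace norm. Since
\[
b^{2k}-a^{2k}=\sum_{i=0}^{2k-1}b^i(b-a)a^{2k-1-i},
\]
each term of \eqref{eq:F} is continuous in the sense of (3). We claim that
\begin{equation}\label{eq:claim}
\bigl|\Tr(b_Y^{2k}-a_Y^{2k})\bigr|\le2k^{1/2}\sum_l\mu_l(b_Y-a_Y)^{1/2}\le Ck^{1/2}\sum_l\mu_l(\tau)^{1/2}
\end{equation}
if $Y$ has finite dimension. The function $\psi(x)=\min(x^{2k},1)$ has Lipschitz constant $2k$ and total variation $2$. Under a selfadjoint rank one perturbation of norm $\mu$, the eigenvalues of a hermitian matrix move, by interlacing, across non-overlapping intervals of total length $\mu$. So the trace of $\psi$ of the matrix changes by at most $\min(2,2k\mu)\le2(k\mu)^{1/2}$. Adding the spectral components of $b_Y-a_Y$ one at a time and using \eqref{eq:sv}, we obtain \eqref{eq:claim}.

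By the continuity just proved, the outer inequality in \eqref{eq:claim} extends to all $Y$. Since $\sum k^{-3/2}<\infty$, we get (2), and then (3) by dominated convergence.
\end{proof}

\subsection{Almost pure subspaces}
We return to a single state $\omega$, with scalar product $\eta$.

\begin{definition}
A closed symplectic subspace $Y$ is \emph{almost pure} if $a_Y^2\approx\pi_Y$.
\end{definition}
This property involves only the restrictions of $\eta$ and $\sigma$ to $Y$.

\begin{lemma}\label{lem:ap}
Let $Y$ be almost pure.
\begin{enumerate}
\item Every bounded linear form on $Y$ equals $\sigma(y,\cdot)$ for a unique $y\in Y$. In particular there is a bounded projection $\Pi_Y$ onto $Y$ along $Y^\sigma$.
\item $Y$ has a cutoff with $\sup_nS_{V_n}(\omega^\G)<\infty$.
\item If $Y'\supset Y$ is almost pure, then so is $Y'\cap Y^\sigma$.
\end{enumerate}
\end{lemma}
\begin{proof}
On $Y$ the operator $a_Y$ is selfadjoint and injective, and $1-a_Y^2$ is compact. Hence $a_Y$ is invertible, which gives (1). It has a basis of eigenvectors, in complex conjugate pairs, with eigenvalues $\pm x_l$ such that $\inf x_l>0$ and $\sum(1-x_l)^{1/2}<\infty$. Let $V_n$ be the real part of the span of the first $n$ pairs. Since $\sfs(1/2x_l)\le C(1-x_l)^{1/2}$, we obtain (2).

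For (3) we may assume $Y'=\cH$, so that $a^2\approx1$. Write $\pi=\pi_Y$. From
\[
\pi-a_Y^2=\pi(1-a^2)\pi+\pi a(1-\pi)a\pi
\]
we get $(1-\pi)a\pi\approx0$, that is $[a,\pi]\approx0$. Thus $\Pi_Y=a_Y^{-1}\pi a\approx\pi$. The space $Z=Y^\sigma$ is the range of $1-\Pi_Y$. It is closed and symplectic, and
\[
\pi_Z=\pi_Z(1-\Pi_Y)^*\approx\pi_Z(1-\Pi_Y)=1-\Pi_Y\approx1-\pi.
\]
Therefore $a_Z^2\approx(1-\pi)a^2\approx\pi_Z$.
\end{proof}

The next lemma produces such subspaces, up to a finite dimensional degeneracy.

\begin{lemma}\label{lem:inter}
Let $Y_0\subset Y_1$ be closed subspaces, with projections $\pi_0,\pi_1$. Assume
\begin{equation}\label{eq:hyp}
(1-a^2)\pi_1\approx0,\qquad(1-\pi_1)a\pi_0\approx0.
\end{equation}
Then there is a closed subspace $Y\supset Y_0$ with $a_Y^2\approx\pi_Y$.
\end{lemma}
\begin{proof}
Let $b=\sgn(a)$, with $\sgn0=0$. On $[-1,1]$ both $|\sgn x-x|$ and $1-(\sgn x)^2$ are bounded by $1-x^2$. So $b-a$ and $1-b^2$ are bounded multiples of $1-a^2$, and
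\[
b\pi_1\approx a\pi_1,\qquad b^2\pi_1\approx\pi_1.
\]
Set $r=\frac12(b^2\pi_1b^2+b\pi_1b)$. This operator is real, satisfies $0\le r\le1$, and commutes with $b$ because $b^3=b$. By \eqref{eq:hyp},
\[
(1-a^2)r\approx0,\qquad r\pi_0\approx\tfrac12(\pi_0+b\pi_1a\pi_0)\approx\tfrac12(\pi_0+b^2\pi_0)\approx\pi_0.
\]
Let $e=1_{[1/2,1]}(r)$. Then $e$ is a bounded multiple of $r$ and $1-e$ is a bounded multiple of $1-r$. It follows that
\[
[e,b]=0,\qquad ae\approx be,\qquad b^2e\approx e,\qquad(1-e)\pi_0\approx0.
\]
Now let $e'=\pi_0+(1-\pi_0)e(1-\pi_0)$ and $\pi=1_{[1/2,1]}(e')$. We have $e'\approx e$, hence $e'(1-e')\approx0$. Since $|1_{[1/2,1]}(x)-x|\le2x(1-x)$ on $[0,1]$, we get $\pi\approx e'\approx e$. The projection $\pi$ is real, and $\pi\ge\pi_0$ because $e'\pi_0=\pi_0$. Finally
\[
(\pi a\pi)^2\approx(ebe)^2=b^2e\approx\pi.\qedhere
\]
\end{proof}

\section{Hadamard states}\label{sec:had}

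\subsection{Klein-Gordon fields}
Let $(M,g)$ be a smooth globally hyperbolic space-time of dimension $1+d\ge2$, and $P=-\Box_g+q$ with $q\in C^\infty(M;\rr)$. Let $\Sigma$ be a smooth spacelike Cauchy surface. We identify a real solution $u$ of $Pu=0$ with its Cauchy data $(u,\partial_nu)|_\Sigma$, and set
\[
\sigma(f,h)=\int_\Sigma(f_1h_0-f_0h_1)\,d{\rm vol}_\Sigma.
\]
For an open set $B\subset\Sigma$ let
\[
\cX(B)=H^{1/2}_{\rm c}(B;\rr)\oplus H^{-1/2}_{\rm c}(B;\rr)
\]
be the space of Sobolev data with compact support in $B$. It is symplectic. If $B\Subset\Sigma$, we denote by $\cH(B)$ its closure in the Sobolev norm, in which $\coinf(B;\rr^2)$ is dense. Note that $\cH(B)\subset\cX(B')$ if $B\Subset B'$.

A state on the Weyl algebra of $\coinf(\Sigma;\rr^2)$ is \emph{Hadamard} if it has finite second moments and its two-point function on $M\times M$ is a distribution satisfying the microlocal spectrum condition of \cite{Ra}. Nothing is assumed about higher moments. We use two known facts.
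\begin{enumerate}
\item[(H1)] The two-point functions of two Hadamard states differ by a smooth function \cite{Ra}.
\item[(H2)] If $\Sigma$ is compact, there is a pure quasi-free Hadamard state with zero mean and covariance $\frac12\sigma(\cdot,j\cdot)$, where $j^2=-1$ and $j$ is a real $2\times2$ matrix of pseudo-differential operators, bounded on $H^{1/2}\oplus H^{-1/2}$. See \cite[Thm. 5.10]{JS} and \cite[Sects. 7, 8.1]{GW}.
\end{enumerate}

\subsection{Local form of the covariance}

\begin{lemma}\label{lem:had}
Let $B\Subset\Sigma$. There are a closed manifold containing a copy of a neighborhood of $\overline B$, and an operator $j$ on it as in {\rm(H2)}, such that every Hadamard state $\omega$ has the following properties.
\begin{enumerate}
\item The mean $m$ is smooth, and $\eta-\frac12\sigma(\cdot,j\cdot)$ has a smooth kernel near $\overline B\times\overline B$.
\item $\omega$ extends by continuity to an admissible state over $\cH(B)$.
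\end{enumerate}
In particular $\eta_1\approx\eta_2$ on $\cH(B)$ for any two Hadamard states.
\end{lemma}
\begin{proof}
Choose $B\Subset B'\Subset B''\Subset\Sigma$. Let $\Sigma_*$ be the double of a compact domain with smooth boundary containing $\overline{B''}$ in its interior. Near $\overline{B''}$ we have $g=-dt^2+g_t$ in Gaussian normal coordinates. Extend $g_t$ and $q$ from there to $\rr\times\Sigma_*$, independently of $t$ for large $|t|$. The resulting space-time is globally hyperbolic, and shares with $M$ a globally hyperbolic neighborhood of $B''$ with Cauchy surface $B''$.

Take $j$ from (H2) on $\Sigma_*$ and apply (H1) in that neighborhood. We find that $\eta^0:=\eta+m\otimes m$ equals $\frac12\sigma(\cdot,j\cdot)$ on $B''$ up to a smooth kernel.

Let $\chi\in\coinf(B'')$ equal $1$ near $\overline{B'}$. For $f\in\coinf(B';\rr^2)$ and $h=\chi jf$,
\[
m(f)^2\le\|(\phi(f)+\ii\phi(h))\Omega\|^2=\eta^0(f,f)+\eta^0(h,h)-\sigma(f,h).
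\]
The right hand side is a quadratic form in $f$ with smooth kernel, because $j$ is pseudo-local and $j^2=-1$. So $m$ is bounded in every Sobolev norm of negative order, hence is smooth on $B'$. This proves (1).

It follows that $\eta(f,f)\le C\|f\|^2$ on $\coinf(B';\rr^2)$. For $f\in\coinf(B;\rr^2)$, the reverse inequality follows from
\[
|\sigma(f,h)|\le2\eta(f,f)^{1/2}\eta(h,h)^{1/2}
\]
by taking the supremum over unit vectors $h\in\coinf(B';\rr^2)$. By \eqref{eq:weyl} and the Weyl relations, $W(f)$ extends to a strongly continuous function on $\cH(B)$. The vector $\phi(f)\Omega$ extends continuously as well, and the identity $W(tf)\Omega-\Omega=\ii\int_0^tW(sf)\phi(f)\Omega\,ds$ passes to the limit. This proves (2).

The last statement holds because smoothing operators on a closed manifold have rapidly decreasing singular values.
\end{proof}

From now on Hadamard states are regarded as states over $\cX(\Sigma)$.

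\section{Entropy differences}\label{sec:diff}

\subsection{Subsystems of finite entropy}

\begin{proposition}\label{prop:split}
Let $\omega$ be Hadamard and $B_0\Subset B\subset\Sigma$. There is a subspace $Y$, almost pure for $\omega$, such that $\cX(B_0)\subset Y\subset\cX(B)$. The elements of $Y$ are supported in a fixed compact subset of $B$.
\end{proposition}
\begin{proof}
Choose $B_0\Subset B_1\Subset B_2\Subset B_3\Subset B$, and take $j$ from Lemma \ref{lem:had} for $B_3$. We work in $\cH=\cH(B_2)$ with scalar product $\eta$, and write $\pi_{B'}$ for the projection onto $\cH(B')$.

Let $B'\Subset B_2$, and let $\chi\in\coinf(B_2)$ equal $1$ near $\overline{B'}$. As forms in $f\in\cH$ and $h\in\cH(B')$, modulo smooth kernels,
\[
\eta(f,\chi jh)\approx\tfrac12\sigma(f,j\chi jh)\approx-\tfrac12\sigma(f,h)=\eta(f,\ii ah).
\]
Hence
\begin{equation}\label{eq:aj}
\ii a\pi_{B'}\approx\chi j\pi_{B'}.
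\end{equation}
Taking $B'=B_0$ and $\chi\in\coinf(B_1)$ gives $(1-\pi_{B_1})a\pi_{B_0}\approx0$. Next apply \eqref{eq:aj} with $B'=B_1$, and again with a set $B'$ containing the support of $\chi$ and a second cutoff function $\chi'$. We get
\[
-a^2\pi_{B_1}\approx\chi'j\chi j\pi_{B_1}\approx-\pi_{B_1}.
\]
Lemma \ref{lem:inter} now gives a closed subspace $Y'$ with $\cH(B_0)\subset Y'\subset\cH(B_2)$ and $a_{Y'}^2\approx\pi_{Y'}$.

The kernel $K=Y'\cap Y'^\sigma$ of $a_{Y'}$ in $Y'$ has finite dimension, and its orthogonal complement $Y''$ in $Y'$ is almost pure. Since $\cX(B_3)$ is symplectic, it contains a subspace $K'$ which $\sigma$ puts in duality with $K$. Subtracting components along $Y''$, we may assume $K'\subset Y''^\sigma$. Then $K+K'$ is symplectic, and so is $Y=Y''\oplus(K+K')$. It is a finite dimensional extension of $Y''$, hence almost pure.
\end{proof}

\subsection{State independence of the divergence}

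\begin{theorem}\label{thm:main}
Let $\omega_1,\omega_2$ be Hadamard states and $B\Subset\Sigma$. For every subspace $Y\subset\cH(B)$, the number
\begin{equation}\label{eq:DS}
\Delta S_Y(\omega_1,\omega_2):=F_Y-D_Y(\omega_1)+D_Y(\omega_2)
\end{equation}
is finite and depends only on $\overline Y$. Moreover:
\begin{enumerate}
\item $\sup_{Y\subset\cH(B)}|\Delta S_Y(\omega_1,\omega_2)|<\infty$;
\item $\Delta S_V(\omega_1,\omega_2)=S_V(\omega_1)-S_V(\omega_2)$ if $V\in\cF(\cH(B))$;
\item $\Delta S_{Y_n}(\omega_1,\omega_2)\to\Delta S_Y(\omega_1,\omega_2)$ if $(Y_n)$ exhausts $Y$.
\end{enumerate}
In particular, writing $\Delta S_B$ for $\Delta S_{\cX(B)}$, we have for every cutoff $(V_n)$ of $\cX(B)$
\[
\lim_{n\to\infty}\bigl(S_{V_n}(\omega_1)-S_{V_n}(\omega_2)\bigr)=\Delta S_B(\omega_1,\omega_2)\in\rr.
\]
\end{theorem}
\begin{proof}
By Proposition \ref{prop:split}, $\cH(B)$ is contained in a subspace which is almost pure for $\omega_i$. Lemmas \ref{lem:ap}(2) and \ref{lem:approx}(4) then give
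\[
0\le D_Y(\omega_i)\le D_{\cH(B)}(\omega_i)<\infty.
\]
By Lemma \ref{lem:had}, Proposition \ref{prop:F} applies on $\cH(B)$. Its parts (2) and (1) give statements (1) and (2) respectively. Statement (3) follows from Proposition \ref{prop:F}(3) and Lemma \ref{lem:approx}(3).
\end{proof}

\begin{remark}
Cutoffs need not be increasing. One may take $V_n=E_n\oplus E_n$, where $E_n$ is spanned by the first $n$ Dirichlet eigenfunctions of $B$, or by finite elements on meshes of size tending to zero.

The number $\Delta S_B$ depends only on the domain of dependence of $B$ and on the restrictions of the states to it. Indeed, $\coinf(B;\rr^2)$ represents the solutions generated by sources in that domain, and the norm is equivalent to $\eta_1^{1/2}$.
\end{remark}

\begin{remark}\label{rem:normal}
The Hadamard condition cannot be replaced by normality. Let $\Sigma$ be compact and $\omega_0$ as in (H2). The quasi-free state with occupation numbers $n_l=1/(l\log^2l)$, $l\ge2$, in an orthonormal basis of modes is normal in the Fock representation of $\omega_0$, since $\sum n_l<\infty$. But $\sum\sfs(n_l+\frac12)=\infty$, so its entropy difference with $\omega_0$ diverges.
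\end{remark}

\subsection{Pure states}
A pure state of a finite system gives equal entropies to complementary subsystems. This survives in the limit.

\begin{proposition}\label{prop:pure}
Let $\Sigma$ be compact.
\begin{enumerate}
\item Every Hadamard state is given by a density matrix in the Fock representation of any pure quasi-free Hadamard state with zero mean.
\item Let $B$ be a domain with smooth boundary and $C=\Sigma\setminus\overline B$. If $\omega_1,\omega_2$ are pure Hadamard states, then $\Delta S_\Sigma(\omega_1,\omega_2)=0$ and $\Delta S_B(\omega_1,\omega_2)=\Delta S_C(\omega_1,\omega_2)$.
\end{enumerate}
\end{proposition}
The proof is in Subsect. \ref{app:pure}.

\section{Locality of the divergence}\label{sec:loc}

\subsection{The mutual information regulator}
Let $B\Subset\Sigma$, $\Gamma=\partial B$ and $C=\Sigma\setminus\overline B$. Using the Riemannian distance of $\Sigma$, set
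\begin{gather*}
U_\epsilon=\{x\in\Sigma:\dist(x,\Gamma)<\epsilon\},\\
B_\epsilon=\{x\in B:\dist(x,\Gamma)>\epsilon\},\qquad C_\epsilon=\{x\in C:\dist(x,\Gamma)>\epsilon\}.
\end{gather*}
The set $C_\epsilon$ need not be relatively compact. We define
\[
I_\epsilon(\omega)=I_\omega\bigl(\cX(B_\epsilon):\cX(C_\epsilon)\bigr).
\]
No choice of modes enters here. As in \cite{CHMY}, $\frac12I_\epsilon$ serves as a regularized entanglement entropy.

\begin{definition}
Two configurations $(M,g,q,\Sigma,B)$ and $(M',g',q',\Sigma',B')$ have the \emph{same germ} if there is a time-orientation preserving isometry from a neighborhood of $\Gamma$ in $M$ onto a neighborhood of $\Gamma'$ in $M'$ which carries $q,\Sigma,B,\Gamma$ to $q',\Sigma',B',\Gamma'$ in these neighborhoods.
\end{definition}

\begin{theorem}\label{thm:local}
\begin{enumerate}
\item $I_\epsilon(\omega)<\infty$ for every Hadamard state $\omega$ and every $\epsilon>0$.
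\item Let two configurations have the same germ, and let $\omega,\omega'$ be Hadamard states on $M,M'$. Then $I_\epsilon(\omega)-I_\epsilon(\omega')$ has a finite limit as $\epsilon\to0$.
\item If $\Sigma$ is compact, $B$ has smooth boundary, and $\omega_1,\omega_2$ are pure Hadamard states on $M$, then
\[
\lim_{\epsilon\to0}\tfrac12\bigl(I_\epsilon(\omega_1)-I_\epsilon(\omega_2)\bigr)=\Delta S_B(\omega_1,\omega_2).
\]
\end{enumerate}
\end{theorem}
\begin{proof}
Proposition \ref{prop:split} gives an almost pure $Y$ with $\cX(B_\epsilon)\subset Y\subset\cX(B)$. Then $\cX(C_\epsilon)\subset Y^\sigma$, and (1) follows from Lemmas \ref{lem:ap}(2) and \ref{lem:approx}(4).

We next note a consequence of Theorem \ref{thm:main} and Lemma \ref{lem:approx}(3). Let $Y_1,Y_2$ be $\sigma$-orthogonal symplectic subspaces of data supported in a fixed compact set, with finite mutual information in two Hadamard states. Passing to the limit along cutoffs, we get
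\begin{equation}\label{eq:IDS}
I_{\omega_1}(Y_1:Y_2)-I_{\omega_2}(Y_1:Y_2)=\bigl(\Delta S_{Y_1}+\Delta S_{Y_2}-\Delta S_{Y_1\oplus Y_2}\bigr)(\omega_1,\omega_2).
\end{equation}
In the situation of (3), $\coinf(\Sigma\setminus\Gamma)$ is dense in $H^{s}(\Sigma)$ for $s\le\frac12$. So by Theorem \ref{thm:main}(3), $I_\epsilon(\omega_1)-I_\epsilon(\omega_2)$ tends to $\Delta S_B+\Delta S_C-\Delta S_\Sigma$. This equals $2\Delta S_B$ by Proposition \ref{prop:pure}.

It remains to prove (2). Fix $r>0$ so small that $U_{5r}\Subset\Sigma$, and that the isometry identifies $U_{5r}$ with $U'_{5r}$ together with the distances to $\Gamma$ and $\Gamma'$. Then $\omega$ and $\omega'$ restrict to Hadamard states on a common globally hyperbolic space-time with Cauchy surface $U_{5r}$. Let $0<\epsilon<r$.

\emph{Step 1: a subsystem around $\Gamma$.} By Proposition \ref{prop:split} there are subspaces $Y,\hat Y$, almost pure for $\omega$, with
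\[
\cX(B_{3r})\subset Y\subset\cX(B_{2r}),\qquad\cX(B\cup U_{2r})\subset\hat Y\subset\cX(B\cup U_{3r}).
\]
Set $Z=\hat Y\cap Y^\sigma$. It is almost pure by Lemma \ref{lem:ap}(3). Its elements vanish on $B_{3r}$, so
\[
\cX(U_{2r})\subset Z\subset\cX(U_{4r}).
\]
The projection of $\cX(\Sigma)$ onto $Z$ along $Z^\sigma$ is $\Pi=\Pi_{\hat Y}-\Pi_Y$.

This projection preserves $\cX(B_\epsilon)$ and $\cX(C_\epsilon)$. Indeed, if $f\in\cX(B_\epsilon)$, then $\Pi f=f-\Pi_Yf\in\cX(B_\epsilon)$. If $f\in\cX(C_\epsilon)$, then $\Pi_Yf=0$. So $f-\Pi f\in\hat Y^\sigma$ vanishes on $B\cup U_{2r}$, and therefore belongs to $\cX(C_\epsilon)$. We obtain
\begin{equation}\label{eq:dec}
\cX(B_\epsilon)=Z_1^\epsilon\oplus Y_1,\qquad\cX(C_\epsilon)=Z_2^\epsilon\oplus Y_2,
\end{equation}
where
\begin{align*}
Z_1^\epsilon&=Z\cap\cX(B_\epsilon),&Y_1&=Z^\sigma\cap\cX(B_r),\\
Z_2^\epsilon&=Z\cap\cX(C_\epsilon),&Y_2&=Z^\sigma\cap\cX(C_r).
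\end{align*}
Here we used that the elements of $Z^\sigma$ vanish on $U_{2r}$.

\emph{Step 2: removal of the rest of the space-time.} By \eqref{eq:chain} and \eqref{eq:dec},
\begin{multline*}
I_\epsilon(\omega)-I_\omega(Z_1^\epsilon:Z_2^\epsilon)=I_\omega(Y_1:Y_2)\\
+I_\omega(Z_1^\epsilon\oplus Z_2^\epsilon:Y_1\oplus Y_2)-I_\omega(Z_1^\epsilon:Y_1)-I_\omega(Z_2^\epsilon:Y_2).
\end{multline*}
The first term on the right is independent of $\epsilon$ and finite by (1). Each of the other three mutual informations increases as $\epsilon\downarrow0$. Each is bounded by $I_\omega(Z:Z^\sigma)$, which is finite because $Z$ has a cutoff with bounded $S_{V_n}(\omega^\G)$. Hence the left hand side converges.

\emph{Step 3: transplantation.} Regard $Z$ as a subspace of $\cX(\Sigma')$. Let $\chi\in\coinf(U_{5r})$ equal $1$ on $U_{4r}$, and set $\Pi'f=\Pi(\chi f)$ for $f\in\cX(\Sigma')$. Then $\Pi'$ is the identity on $Z$, and $f-\Pi'f$ is $\sigma$-orthogonal to $Z$. By Step 1, $\Pi'$ preserves $\cX(B'_\epsilon)$ and $\cX(C'_\epsilon)$. Thus \eqref{eq:dec} holds on $\Sigma'$, with the same spaces $Z_i^\epsilon$ and new spaces $Y_i'$.

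On $Z$ we have $\eta'\approx\eta$. By Proposition \ref{prop:F}, $S_{V_n}(\omega'^{\,\G})$ is bounded along the cutoff used in Step 2. That step therefore applies to $\omega'$, and $I_\epsilon(\omega')-I_{\omega'}(Z_1^\epsilon:Z_2^\epsilon)$ converges.

\emph{Step 4: comparison near $\Gamma$.} Apply \eqref{eq:IDS} to $Z_1^\epsilon,Z_2^\epsilon$ in the common space-time. The spaces $Z_1^\epsilon$, $Z_2^\epsilon$ and $Z_1^\epsilon\oplus Z_2^\epsilon$ increase as $\epsilon\downarrow0$, so each family exhausts its union. By Theorem \ref{thm:main}(3), $I_\omega(Z_1^\epsilon:Z_2^\epsilon)-I_{\omega'}(Z_1^\epsilon:Z_2^\epsilon)$ converges. Together with Steps 2 and 3 this proves (2).
\end{proof}

\subsection{Renormalized entropy}
For each germ $\mathfrak g$, choose a configuration representing it and a Hadamard state on it. Let $c_\epsilon(\mathfrak g)$ be the corresponding value of $\frac12I_\epsilon$. Theorem \ref{thm:local}(2) can then be restated as follows.

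\begin{corollary}
For every configuration with germ $\mathfrak g$ and every Hadamard state $\omega$, the limit
\[
S_{\rm ren}(\omega,B)=\lim_{\epsilon\to0}\bigl(\tfrac12I_\epsilon(\omega)-c_\epsilon(\mathfrak g)\bigr)
\]
exists and is finite. Other choices change $S_{\rm ren}$ by a function of $\mathfrak g$ alone.
\end{corollary}

\section{Entropy and energy}\label{sec:en}

\subsection{Relative entropy}
Fix $B\Subset\Sigma$ and a quasi-free Hadamard state $\omega_0$ with zero mean, covariance $\eta_0$ and density matrices $\rho_V^0$. Set
\[
S_B(\omega\|\omega_0)=\sup_{V\in\cF(\cX(B))}S(\rho_V\|\rho_V^0).
\]
If $\omega$ is normal on the von Neumann algebra of $B$ in the representation of $\omega_0$, this is Araki's relative entropy, by martingale convergence \cite[Ch. 5]{OP}. By Lemma \ref{lem:approx} and lower semi-continuity of relative entropy, it is the limit of $S(\rho_{V_n}\|\rho^0_{V_n})$ along any cutoff.

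For $u\in C^\infty(\Sigma;\rr^2)$, let $\omega_u$ be the coherent state with covariance $\eta_0$ and mean $\sigma(u,\cdot)$. Let $k_B(u)=S_B(\omega_u\|\omega_0)$, and let $k_V(u)$ be the corresponding relative entropy on $V$.

Consider one mode with eigenvalues $\pm x$, $x<1$. Its state is thermal, at inverse temperature $2\artanh x$. If $\sigma(u,\cdot)=\eta_0(\hat u,\cdot)$ on this mode, then
\[
k_V(u)=\frac{\artanh x}{2x}\,\eta_0(\hat u,\hat u)=\frac14\int_{-1}^1\eta_0\bigl(\hat u,(1+ta_V)^{-1}\hat u\bigr)\,dt.
\]
For $x=1$ both sides are infinite unless $\hat u=0$. Summing over modes and using monotone convergence, we obtain
\begin{equation}\label{eq:k}
k_B(u)=\frac14\int_{-1}^1\ \sup_{f\ne0}\ \frac{|\sigma(u,f)|^2}{\eta_0(f,f)+\frac{\ii t}2\sigma(f,f)}\,dt.
\end{equation}
Here $f$ runs over the complexification of any dense subspace of $\cH(B)$.

Suppose that $k_B$ is finite on $C^\infty(\Sigma;\rr^2)$. Then $k_B^{1/2}=\sup_Vk_V^{1/2}$ is an everywhere finite supremum of continuous seminorms on a Fr\'echet space, so it is continuous. The quadratic form $k_B$ therefore has a distribution kernel, supported in $\overline B\times\overline B$. It can be paired with the Cauchy data of the difference $w$ of the two-point functions of $\omega$ and $\omega_0$, which is smooth. We call $\langle k_B,w\rangle$ the \emph{modular energy} of $\omega$.

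\begin{theorem}\label{thm:casini}
Assume that $k_B(u)<\infty$ for all smooth $u$. Then for every Hadamard state $\omega$,
\[
S_B(\omega\|\omega_0)=\langle k_B,w\rangle-\Delta S_B(\omega,\omega_0)<\infty.
\]
In particular $\Delta S_B(\omega,\omega_0)\le\langle k_B,w\rangle$.
\end{theorem}
\begin{proof}
Choose $n$ such that $k_B$ is continuous for the $C^n$ norm. Cut off $w$ outside a neighborhood of $\overline B\times\overline B$, and diagonalize it as a symmetric trace class operator on a Sobolev space of high order. This gives smooth data $u_l$ and signs $\varepsilon_l$ such that, near $\overline B\times\overline B$,
\begin{equation}\label{eq:w}
w=\sum_l\varepsilon_l\,u_l\otimes u_l,\qquad\sum_l\|u_l\|_{C^n}^2<\infty.
\end{equation}
Let $V\in\cF(\cX(B))$. Every linear form on $V$ is $\sigma(u,\cdot)$ for some smooth $u$. As $k_V$ is finite, $\rho_V^0$ has no pure mode. Thus $K_V=-\log\rho_V^0$ is a quadratic form in the fields plus a constant.

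The quantity $\omega(K_V)-\omega_0(K_V)$ is linear in $w$. For the coherent state $\omega_u$ we have $w=u\otimes u$, and it equals $k_V(u)$ because $S_V(\omega_u)=S_V(\omega_0)$. Hence
\[
S(\rho_V\|\rho_V^0)=\sum_l\varepsilon_lk_V(u_l)-\bigl(S_V(\omega)-S_V(\omega_0)\bigr).
\]
Let $V$ run along a cutoff. Since $k_V(u_l)\le k_B(u_l)$ and $\sum k_B(u_l)<\infty$, the sum tends to $\sum\varepsilon_lk_B(u_l)=\langle k_B,w\rangle$. The last term converges by Theorem \ref{thm:main}.
\end{proof}

\begin{corollary}
Let $\omega_0$ be the vacuum of a field of positive mass on Minkowski space. Every Hadamard state has finite relative entropy with respect to $\omega_0$ in every bounded open set $B\subset\{t=0\}$.
\end{corollary}
\begin{proof}
We may assume $B\subset\{x_1>0\}$ and, when computing $k_B(u)$, that $u$ has compact support. By \cite{CLR}, the relative entropy of $\omega_u$ in this half-space is $2\pi\int_{x_1>0}x_1T_{00}(u)\,dx$. This is finite and bounds $k_B(u)$.
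\end{proof}

\subsection{The de Sitter horizon}
Let $d\ge2$ and
\[
M=\{(X_0,X_1,y)\in\rr^2\times\rr^d:-X_0^2+X_1^2+|y|^2=1\}.
\]
Let $q>0$ be constant, and let $\omega_0$ be the Bunch-Davies state, which is pure, quasi-free, Hadamard and invariant \cite{Al}. The horizon
\[
N=\{X_0=X_1=v,\ y\in\mathbb S^{d-1}\}
\]
has affine parameter $v$.

A function $\gamma\in C^\infty(\mathbb S^{d-1};\rr)$ defines the cut $\{v=\gamma(y)\}$ of $N$. Let $\Sigma_\gamma$ be a smooth spacelike Cauchy surface through the cut, and let $B_\gamma=\Sigma_\gamma\cap\{X_0<X_1\}$ be the part of it which is visible to an observer with future horizon $N$. We identify all the spaces $\cH(\Sigma_\gamma)$ with the completion $\cH$ of the smooth solutions for $\eta_0$.

Let $\fh$ be the completion of $\coinf(N;\rr)$ for the quadratic form $\int\psi\,|D_v|\psi\,dv\,dy$, where $D_v=-\ii\partial_v$. Let $\fh_\gamma$ be the closure in $\fh$ of $\coinf(\{v>\gamma\})$. The next lemma is a version of the description of invariant states by horizon data \cite{KW,DMP}. It is proved in Subsect. \ref{app:hor}.

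\begin{lemma}\label{lem:hor}
\begin{enumerate}
\item A surface $\Sigma_\gamma$ exists for every $\gamma$.
\item There are $\delta>0$ and $n$ such that on $N$, for all smooth solutions,
\[
|u|+\langle v\rangle|\partial_vu|\le C\langle v\rangle^{-\delta}\|u\|_{C^n},
\]
where the norm is that of the Cauchy data.
\item Restriction to $N$ extends to a unitary map $\cH\to\fh$. It carries $\sigma$ to $2\int\partial_v\psi\,\psi'\,dv\,dy$, and the complex structure of $\omega_0$ to $\pm\ii\sgn(D_v)$.
\item This map carries $\cH(B_\gamma)$ onto $\fh_\gamma$.
\end{enumerate}
\end{lemma}

For a Hadamard state $\omega$ we write
\[
S_\gamma(\omega)=\Delta S_{B_\gamma}(\omega,\omega_0)
\]
for the vacuum-subtracted von Neumann entropy outside the cut. The renormalized stress-energy tensor of $\omega_0$ is proportional to $g$. So, for the minimally coupled field, $\langle T_{vv}\rangle_\omega=\partial_v\partial_{v'}w$ on the diagonal of $N\times N$.

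The first order perturbation of the area of the cut is obtained by solving the linearized Raychaudhuri equation $\partial_v\theta=-8\pi G\langle T_{vv}\rangle_\omega$ with $\theta\to0$ as $v\to+\infty$, as in \cite{Wa}. It is
\[
\delta A(\gamma)=\delta A(\infty)-8\pi G\int_{v>\gamma}(v-\gamma)\langle T_{vv}\rangle_\omega\,dv\,dy.
\]

\begin{theorem}\label{thm:dS}
Let $\omega$ be any Hadamard state on de Sitter space. For every smooth cut,
\begin{equation}\label{eq:dS}
S_{B_\gamma}(\omega\|\omega_0)=2\pi\int_{v>\gamma}(v-\gamma)\langle T_{vv}\rangle_\omega\,dv\,dy-S_\gamma(\omega),
\end{equation}
and all three terms are finite. Moreover:
\begin{enumerate}
\item \emph{(Generalized second law.)} The function $\gamma\mapsto\delta A(\gamma)/4G+S_\gamma(\omega)$ is non-decreasing, and is at most $\delta A(\infty)/4G$.
\item \emph{(Quantum null energy condition.)} For every smooth $\xi\ge0$ on $\mathbb S^{d-1}$,
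\[
\frac{d^2}{d\lambda^2}S_{\gamma+\lambda\xi}(\omega)\le2\pi\int_{\mathbb S^{d-1}}\xi(y)^2\,\langle T_{vv}\rangle_\omega\bigl(\gamma(y)+\lambda\xi(y),y\bigr)\,dy
\]
in the sense of distributions in $\lambda\in\rr$.
\end{enumerate}
\end{theorem}
\begin{proof}
By Lemma \ref{lem:hor} we can evaluate \eqref{eq:k} with $f\in\coinf(\{v>\gamma\})$. Set $z=\log(v-\gamma(y))$. On a half-line one has $|D_v|v_+^{\ii\kappa}=\kappa\coth(\pi\kappa)\,v^{\ii\kappa-1}$. So the denominator in \eqref{eq:k} is
\[
\int\overline f\,D_z\bigl(\coth(\pi D_z)\pm t\bigr)f\,dz\,dy,
\]
and the numerator is $|2\int\partial_zu\,f\,dz\,dy|^2$. Note that $\partial_zu\in L^2(dz\,dy)$ by Lemma \ref{lem:hor}(2). The supremum is four times the quadratic form of the inverse operator at $\partial_zu$. Since
\[
\int_{-1}^1\frac{dt}{\kappa(\coth\pi\kappa\pm t)}=2\pi,
\]
we find
\[
k_{B_\gamma}(u)=2\pi\int(\partial_zu)^2\,dz\,dy=2\pi\int_{v>\gamma}(v-\gamma)(\partial_vu)^2\,dv\,dy<\infty.
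\]
Theorem \ref{thm:casini} therefore applies. As $\Sigma_\gamma$ is compact, we can take the expansion \eqref{eq:w} on all of it, with $n$ as large as we wish. By Lemma \ref{lem:hor}(2) it can be integrated term by term on $N$. This proves \eqref{eq:dS}.

By \eqref{eq:dS}, the function in (1) equals $\delta A(\infty)/4G-S_{B_\gamma}(\omega\|\omega_0)$. The relative entropy is non-negative, and it decreases as $\gamma$ increases because $\fh_\gamma$ does. This proves (1).

For (2) we use the following result \cite[Thm. 1]{Fa}, proved earlier in \cite{CF} under a finite energy hypothesis. Let $\mathcal R$ be a von Neumann algebra with cyclic and separating vector $\Omega_0$. Let $U(\lambda)$ be a unitary group with positive generator, which fixes $\Omega_0$ and satisfies $U(\lambda)\mathcal RU(\lambda)^*\subset\mathcal R$ for $\lambda\ge0$. Then the relative entropy of any normal state with respect to $\Omega_0$ on $U(\lambda)\mathcal RU(\lambda)^*$ is a convex function of $\lambda$.

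Take for $\mathcal R$ the algebra of $\fh_\gamma$ in the Fock representation of $\omega_0$. The vacuum is cyclic and separating for it, as for any half-line, since a function of positive frequency which is constant on a half-line is constant. The translations $v\mapsto v+\lambda\xi(y)$ form a unitary group on $\fh$ with positive generator $\xi(y)|D_v|$, and carry $\fh_\gamma$ to $\fh_{\gamma+\lambda\xi}$. Let $U(\lambda)$ be their second quantization. The state $\omega$ is normal by Proposition \ref{prop:pure}(1).

Hence $\lambda\mapsto S_{B_{\gamma+\lambda\xi}}(\omega\|\omega_0)$ is convex. Differentiating \eqref{eq:dS} twice gives (2).
\end{proof}

\appendix
\section{Auxiliary proofs}\label{app}

\subsection{Proof of Proposition \ref{prop:pure}}\label{app:pure}
Let $\omega_0$ be a pure quasi-free Hadamard state with zero mean and covariance $\eta_0=\frac12\sigma(\cdot,j\cdot)$. We view $\cH=\cH(\Sigma)$ as a complex Hilbert space with complex structure $j$ and squared norm $2\eta_0$.

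\emph{Step 1.} For a Hadamard state $\omega$, the expected number of particles in a normalized mode $f$ is
\[
n(f)=\tfrac12\|(\phi(f)+\ii\phi(jf))\Omega\|^2.
\]
This is a positive hermitian form which vanishes for $\omega=\omega_0$, so it belongs to $\cJ$ by (H1). Let $(e_l)$ be an orthonormal basis of eigenvectors, with eigenvalues $n_l$. Let $E_k$ be the complex span of $e_1,\dots,e_k$.

The probability that any given finite set of modes beyond the $k$-th is empty is at least $1-\sum_{l>k}n_l$. It follows that the tensor products of $\rho_{E_k}$ with the vacuum of the remaining modes form a Cauchy sequence in trace norm. Its limit represents $\omega$. This proves (1).

\emph{Step 2.} If $\omega$ is pure, it is a vector state. So $S_{E_k}(\omega)$ equals the entropy of the remaining modes, which is at most $\sum_{l>k}\sfs(n_l+\frac12)$. This tends to $0$, and $S_{E_k}(\omega_0)=0$. Hence $\Delta S_\Sigma(\omega,\omega_0)=0$.

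\emph{Step 3.} Let $V\in\cF(\cH)$ and $E'_k=E_k+V+jV$. Then $(E_k')$ is a cutoff of $\cH$, and $(E'_k\cap V^\sigma)$ is a cutoff of $V^\sigma$. Since $\omega_0$ is pure on $E_k'$, we have $S_{E'_k\cap V^\sigma}(\omega_0)=S_V(\omega_0)$. The Araki-Lieb inequality and Step 2 give
\[
|S_{E'_k\cap V^\sigma}(\omega)-S_V(\omega)|\le S_{E'_k}(\omega)\to0.
\]
Thus $\Delta S_{V^\sigma}(\omega,\omega_0)=\Delta S_V(\omega,\omega_0)$.

Now let $(V_n)$ be an increasing cutoff of $\cX(B)$. The spaces $V_n^\sigma$ decrease to the space of data supported in $\overline C$. This space is $\cH(C)$, because the boundary is smooth. We have $D_{V_n^\sigma}(\omega)\ge D_{\cH(C)}(\omega)$ and $D_Y(\omega_0)=0$ for all $Y$. By \eqref{eq:DS} and Proposition \ref{prop:F}(3),
\[
\Delta S_B(\omega,\omega_0)=\lim_n\Delta S_{V_n^\sigma}(\omega,\omega_0)\le\Delta S_C(\omega,\omega_0).
\]
Exchanging $B$ and $C$ gives equality. Subtracting the results for $\omega=\omega_1$ and $\omega=\omega_2$ proves (2). \qed

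\subsection{Proof of Lemma \ref{lem:hor}}\label{app:hor}
\emph{Proof of (1).} Write $X_0=\tan T$ and $X_1=\sin\alpha/\cos T$. The metric is conformal to $-dT^2+d\alpha^2+\cos^2\!\alpha\,g_{\mathbb S^{d-1}}$, and $N=\{T=\alpha\}$.

Choose $\vartheta$ with $0\le\vartheta'\le1$, equal to $\alpha$ on an interval containing $0$ and the range of $\arctan\gamma$, and constant near $\pm\pi/2$. Choose $\chi\in\coinf(]-\pi/2,\pi/2[)$ equal to $1$ on the support of $\vartheta'$. For small $\epsilon>0$, the function
\[
T=(1-\epsilon)\vartheta(\alpha)+\epsilon\chi(\alpha)\arctan\gamma
\]
on $\mathbb S^d$ has squared gradient at most $(1-\epsilon)^2+C\epsilon^2<1$. Its graph is a Cauchy surface through the cut.

\emph{Proof of (2).} Write $X_0=\sinh t$ and $(X_1,y)=\zeta\cosh t$ with $\zeta\in\mathbb S^d$. The equation reads
\[
\partial_t^2u+d\tanh t\,\partial_tu-\cosh^{-2}\!t\,\Delta_\zeta u+qu=0.
\]
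For small $\epsilon>0$ consider, with norms in $L^2(\mathbb S^d)$,
\[
\mathcal E=\|\partial_tu\|^2+\cosh^{-2}\!t\,\|\nabla u\|^2+q\|u\|^2+\epsilon(u|\partial_tu).
\]
It is equivalent to the sum of its first three terms, and satisfies $\mathcal E'\le-2\delta\mathcal E$ for $t\ge1$ and some $\delta>0$. Commuting with $\Delta_\zeta$ and reversing time, we see that $u$, $\partial_tu$ and $\nabla_\zeta u$ are $O(\ee^{-\delta|t|})$. On $N$ we have $v=\sinh t$ and $|d\zeta/dt|=1/\cosh t$, which gives (2).

\emph{Proof of (3).} Decompose $u|_N$ by a dyadic partition of unity in $v$. By (2) and the inequality $\|\psi\|_\fh^2\le\|\psi\|_{L^2}\|\partial_v\psi\|_{L^2}$, the piece at scale $R$ has norm $O(R^{-\delta})$. So $u|_N\in\fh$, and it depends continuously on the smooth data.

Apply Stokes' theorem to the symplectic current in the regions $\{0\le X_0\le X_1\}$ and $\{X_1\le X_0\le0\}$, truncated at $|t|=t_0$. The caps at $|t|=t_0$ have bounded volume, so their flux tends to zero. This gives the formula for $\sigma$.

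The complex structure of $\omega_0$ acts by one and the same factor $\pm\ii$ on the solutions
\[
Y_l(X_1,y)\;{}_2F_1\Bigl(l+\Delta_+,\,l+\Delta_-;\,l+\tfrac{d+1}2;\,\tfrac{1-\ii X_0}2\Bigr),
\]
which are those that continue regularly to a Euclidean hemisphere \cite{Al}. Here $Y_l$ is a homogeneous harmonic polynomial of degree $l$, and $\Delta_++\Delta_-=d$, $\Delta_+\Delta_-=q$. On $N$ these solutions are holomorphic and polynomially bounded in ${\rm Im}\,v\le0$. So their Fourier transforms are supported in a fixed half-line, and $j$ acts on their real parts as $\pm\ii\sgn(D_v)$.

Since $\eta_0=\frac12\sigma(\cdot,j\cdot)$ is positive, we get $\eta_0(u,u)=\|u|_N\|_\fh^2$ on the span of these real parts. By density, restriction is a complex linear isometry from $\cH$ into $\fh$.

By Fourier transformation in $v$, with dual variable $k>0$, the space $\fh$ is a weighted $L^2$ space in $p=ky\in\rr^d\setminus\{0\}$. The range of the isometry is invariant under the space-time isometries preserving $N$. These include the null rotations $v\mapsto v+c\cdot y$, $c\in\rr^d$, which act as multiplication by $\ee^{\ii c\cdot p}$. So the range consists of the functions supported in some measurable set. Boosts and rotations act by dilations and rotations of $p$, so this set has full measure. This proves (3).

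\emph{Proof of (4).} The set $\{X_0\ge X_1\}$ is a future set and $\Sigma_\gamma$ is acausal. Hence no point of $B_\gamma$ is causally related to a point of $N\cap\{v\le\gamma\}$. A solution with data in $\coinf(B_\gamma)$ therefore vanishes near that set. By the dyadic decomposition above, its restriction lies in $\fh_\gamma$. Thus $\cH(B_\gamma)$ is mapped into $\fh_\gamma$.

In the same way, solutions with data in $\coinf(\Sigma_\gamma\setminus\overline{B_\gamma})$ vanish on $N\cap\{v\ge\gamma\}$. By (3), an element of $\fh_\gamma$ is the image of some $f\in\cH$, and $f$ is $\sigma$-orthogonal to all these solutions. So $f$ is supported in $\overline{B_\gamma}$. Since the boundary is smooth, $f\in\cH(B_\gamma)$. \qed

\end{document}
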